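\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\CC{{\mathbb C}}
\def\BB{{\mathbb B}}
\def\PP{{\mathbb P}}
\def\B{{\mathcal B}}
\def\O{\Omega}
\def\p{\partial}
\def\sm{\setminus}
\def\Ric{\operatorname{Ric}}
\def\Re{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}
\title{\bf Bergman metrics with scalar curvature bounded from below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\footnotesize
\noindent Huang and Li proved that a bounded pseudoconvex domain whose Bergman metric has constant holomorphic sectional curvature is a ball with a pluripolar set removed. We show that the completeness contained in this statement is a general phenomenon. If the Bergman metric of a bounded pseudoconvex domain has constant scalar curvature, or more generally if each iterated Laplacian of its scalar curvature is bounded from below, then the domain is a complete K\"ahler manifold with a closed pluripolar set removed. A lower bound for the scalar curvature alone forces the Bergman volume density to blow up at every non-removable boundary point. It follows that, on every bounded pseudoconvex domain in $\CC^n$, the infimum of the scalar curvature is at most $-n/(n+1)$. This proves, for bounded domains, the conjecture of Huang and Li that the holomorphic sectional curvature has no positive lower bound. No boundary regularity is assumed.
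\end{abstract}

\section{Introduction}

This paper concerns the effect of curvature on the completeness of a Bergman metric. By a theorem of Lu \cite{Lu}, a bounded domain whose Bergman metric is complete and has constant holomorphic sectional curvature is biholomorphic to the ball. Deleting a closed pluripolar set destroys completeness without changing the metric. After partial results of Dong and Wong \cite{DW}, Huang and Li \cite{HL1,HL2} proved that, for pseudoconvex domains of constant curvature, nothing else can happen.

Ebenfelt, Treuer and Xiao \cite{ETX} replaced the ball in this theorem by any bounded domain with a complete Bergman metric; their paper also describes related work of Yuan, Loi--Palmieri and Zimmer. In these results a complete model is known in advance, and the given metric is assumed to be locally isometric to it. No such model is available for Einstein metrics, which are the subject of Yau's problem \cite{Ya}, or for metrics of constant scalar curvature. The recent work on the latter \cite{EG,HHL,HX,LL} relies on the asymptotics of the Bergman kernel at regular boundary points.

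Our first theorem constructs the complete model from the curvature. We write $g$ for the Bergman metric, $\Delta$ for its Laplacian, and $S$ for its scalar curvature, normalized so that $S=-n$ on the unit ball $\BB^n$. For a bounded domain $\O$ we put
$$
\O^*=\{z\in\CC^n:\ U\sm\O \hbox{ is pluripolar for some neighborhood } U \hbox{ of } z\}.
$$
The domains $\O$ and $\O^*$ have the same Bergman space. Pluripolar always means locally pluripolar.

\begin{theorem}\label{A}
Let $\O\subset\CC^n$ be a bounded pseudoconvex domain. Suppose that $\Delta^kS$ is bounded from below for each $k\ge0$. Then there are a complete real analytic K\"ahler manifold $\widehat\O$ and a closed pluripolar set $P\subset\widehat\O$ such that $(\O,g)$ is biholomorphically isometric to $\widehat\O\sm P$. The inclusion $\O\to\CC^n$ extends to a holomorphic map $F:\widehat\O\to\CC^n$, which maps the complement of its critical set biholomorphically onto $\O^*$. Moreover, $\inf_\O S\le -n$.
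\end{theorem}

The hypothesis holds when $S$ is constant, and when the curvature tensor and each of its covariant derivatives are bounded. In particular, we obtain the following.

\begin{corollary}\label{B}
Let $\O\subset\CC^n$ be a bounded pseudoconvex domain whose Bergman metric has constant scalar curvature $S$. Then $S\le-n$, and $\O$ is the complement of a closed pluripolar set in a complete K\"ahler manifold $\widehat\O$ of constant scalar curvature. If $g$ is Einstein, then $\widehat\O$ is K\"ahler--Einstein with $\Ric=-\lambda g$ and $\lambda\ge1$. If $g$ has constant holomorphic sectional curvature, then $\widehat\O$ is the ball.
\end{corollary}

The last assertion is the theorem of Huang and Li for bounded domains. The one before it shows that every bounded pseudoconvex Bergman--Einstein domain is complete up to a pluripolar set.

We next assume only a lower bound for $S$. Let $\Lambda(z)^2$ be the largest eigenvalue of the matrix $(g_{i\bar j}(z))$.

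\begin{theorem}\label{C}
Let $\O\subset\BB^n$ be a pseudoconvex domain with $S\ge-a$, where $a\ge0$, and put $L=\sqrt{n(n+1)+a}$. Then for every $z\in\O^*$ the ellipsoid
$$
E(z)=\Big\{z+X:\ |X|_{g(z)}<\frac1{8L\Lambda(z)}\Big\}
$$
is contained in $\O^*$. Consequently,
\begin{equation}\label{blow}
\det g(z)\ \ge\ \Lambda(z)^2\ \ge\ \frac{1}{8L\,\operatorname{dist}(z,\p\O^*)},\qquad z\in\O^*.
\end{equation}
\end{theorem}

Thus $\log\det g$ is an exhaustion function of $\O^*$ with bounded Laplacian. It can replace completeness in arguments based on the maximum principle, and this gives a statement free of any curvature hypothesis.

\begin{corollary}\label{D}
For every bounded pseudoconvex domain $\O\subset\CC^n$, the scalar curvature $S$ and the holomorphic sectional curvature $H$ of the Bergman metric satisfy
$$
\inf S\le-\frac n{n+1},\qquad \inf H\le-\frac2{(n+1)^2}.
$$
\end{corollary}

At the end of Section 3 of \cite{HL1} (in the arXiv version), Huang and Li conjectured that the holomorphic sectional curvature of the Bergman metric of a Stein manifold cannot have a positive lower bound. Their later examples \cite{HL2} show that some restriction on the manifold is needed. Corollary \ref{D} proves the conjecture for all bounded pseudoconvex domains. We do not settle it for unbounded domains, where the Bergman space can be nontrivial and finite dimensional \cite{Yu}. Nor do we obtain in Corollary \ref{D} the constant $-n$, which we expect to be the right one.

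Theorem \ref{C} fails without pseudoconvexity, as a spherical shell shows. It fails without a curvature bound for a disc from which a sequence of sufficiently small discs has been removed. The Hartogs triangle $\{|z_1|<|z_2|<1\}$ shows that $\widehat\O$ need not be equal to $\O^*$: in this case $\O^*=\O$, while $\widehat\O$ is the bidisc.

The proofs start from an estimate for the Bergman kernel along rays, which also gives the following.

\begin{theorem}\label{E}
Let $\O\subset\CC^n$ be a bounded pseudoconvex domain and let $z\in\O$. For almost every unit vector $u$, the segment from $z$ to $\p\O$ in the direction $u$ has infinite Bergman length.
\end{theorem}

A lower bound for $S$ keeps the metric bounded along all short segments issuing from a point. Almost none of these segments can therefore meet the boundary, and we deduce that the boundary is pluripolar nearby. As in \cite{HL1}, the last step uses a theorem of Pflug and Zwonek \cite{PZ}. For Theorem \ref{A} we use \eqref{blow} as a barrier in Bernstein's gradient estimate, and obtain Cauchy estimates of uniform radius on the incomplete manifold $\O^*$.

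Several ingredients have classical antecedents. Testing the Bergman kernel with Cauchy transforms goes back to Carleson \cite{Car}; see also Zwonek \cite{Zw}. The proof of Lemma \ref{segment} is the argument for Dikin ellipsoids of self-concordant functions \cite{NN}. The extension of an Einstein submanifold of a finite dimensional projective space to a complete one is due to Hulin \cite{Hu}.

Section 2 fixes the notation and recalls the results we quote. Section 3 contains the estimate along rays and the proof of Theorem \ref{E}. Theorem \ref{C} and Corollary \ref{D} are proved in Section 4. In Section 5 we prove Theorem \ref{A} and Corollary \ref{B}, and formulate two conjectures.

\section{Notations and definitions}

Throughout, $\O$ is a bounded pseudoconvex domain. After a dilation we assume that $\O\subset\BB^n$. Let $A^2(\O)$ be its Bergman space, $K(z,w)$ its Bergman kernel, and $K(z)=K(z,z)$. We write
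$$
g_{i\bar j}=\p_i\p_{\bar j}\log K,\quad \Ric_{i\bar j}=-\p_i\p_{\bar j}\log\det g,\quad
\Delta=\sum g^{\bar ji}\p_i\p_{\bar j},\quad S=-\Delta\log\det g.
$$
The length of $X\in\CC^n$ is $|X|_g=(\sum g_{i\bar j}X_i\overline{X_j})^{1/2}$, and $|X|$ is its Euclidean length. The holomorphic sectional curvature is $H(X)=R(X,\bar X,X,\bar X)/|X|_g^4$. Its mean value over the unit sphere is $2S/(n(n+1))$. For a bounded open set $G\subset\CC$, not necessarily connected, $K_G$ is its Bergman kernel on the diagonal.

We quote three results.

\begin{itemize}
\item[(I)] (Ohsawa--Takegoshi \cite{OT}.) There is $c_n>0$ such that $K\ge c_nK_{\O\cap\ell}$ on $\O\cap\ell$ for every complex affine line $\ell$.
\item[(II)] Square integrable holomorphic functions extend across relatively closed pluripolar sets; see \cite[Lemma 1]{Ir}, and \cite{Car} for $n=1$.
\item[(III)] (Pflug--Zwonek \cite[Lemma 11]{PZ}.) If $p\in\p\O$ and $\limsup_{z\to p}K(z)<\infty$, then $p\in\O^*$.
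\end{itemize}

The set $\O^*$ is a domain in $\BB^n$ in which $\O$ is dense, and $\O^*\sm\O$ is relatively closed and pluripolar. By (II), $A^2(\O^*)=A^2(\O)$. We use the same letters for the kernel and the metric of $\O^*$. Curvature inequalities on $\O$ persist on $\O^*$ by continuity.

An orthonormal basis $\{e_j\}_{j\ge0}$ of $A^2(\O)$ defines the Bergman--Bochner map
$$
\B=[e_0,e_1,\dots]:\O^*\to\PP^\infty .
$$
It is a one-to-one holomorphic immersion, isometric for the Fubini--Study metric \cite{Ko}. The Fubini--Study distance $\theta$ between $\B(z)$ and $\B(w)$ satisfies
\begin{equation}\label{angle}
|K(w,z)|^2=K(z)K(w)\cos^2\theta .
\end{equation}
In the affine chart $[1,y]$, $y\in\ell^2$, the Fubini--Study metric lies between $(1+\|y\|^2)^{-2}\|dy\|^2$ and $\|dy\|^2$.

We call the basis {\it adapted to} $z\in\O^*$ if $e_0=K(\cdot,z)/\sqrt{K(z)}$ and $de_j(z)=0$ for $j>n$. Such a basis exists, and it satisfies $e_j(z)=0$ for $j\ge1$. Write
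$$
\gamma=(e_j/e_0)_{j\ge0}=(1,\xi,\psi),\qquad \xi=(\xi_1,\dots,\xi_n).
$$
Then $\xi$ is a coordinate system centered at $z$, and $\psi$ is an $\ell^2$-valued holomorphic function with $\psi=O(|\xi|^2)$. The metric $g$ has the potential
\begin{equation}\label{pot}
D=\log\big(1+|\xi|^2+\|\psi\|^2\big).
\end{equation}
Every term in the Taylor series of $D-|\xi|^2$ has degree at least two in $\xi$ and at least two in $\bar\xi$. So at $\xi=0$ the metric is the identity matrix and its Christoffel symbols vanish. With $\psi_{ij}=\p^2\psi/\p\xi_i\p\xi_j(0)$, we also have
\begin{equation}\label{gauss}
R_{i\bar jk\bar l}=\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj}-\langle\psi_{ik},\psi_{jl}\rangle,\qquad
S(z)=n(n+1)-\sum_{i,j}\|\psi_{ij}\|^2 .
\end{equation}

Let $\Gamma(X,Y)$ be the vector with components $\sum\Gamma^k_{ij}X_iY_j$, where $\Gamma^k_{ij}$ are the Christoffel symbols of $g$ in the Euclidean coordinates. The first inequality below is a form of Lu's comparison of the Carath\'eodory and Bergman metrics.

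\begin{lemma}\label{chr}
At every point of $\O^*$ and for all $X,Y\in\CC^n$,
$$
|X|\le|X|_g,\qquad |\Gamma(X,Y)|\le\big(n(n+1)-S\big)^{1/2}|X|_g|Y|_g .
$$
\end{lemma}

\begin{proof}
Choose a basis adapted to the point, and let $h$ be a linear form on $\CC^n$ of norm one. Since $|h|\le1$ on $\O$, we have $he_0=\sum c_ke_k$ with $\sum|c_k|^2\le1$. Thus $h=\sum c_k\gamma_k$, and at $\xi=0$
$$
\sum_i\Big|\frac{\p h}{\p\xi_i}\Big|^2\le1,\qquad \Big|\frac{\p^2h}{\p\xi_i\p\xi_j}\Big|\le\|\psi_{ij}\| .
$$
These derivatives are the components of $dh$ and of the covariant Hessian $\nabla dh$ in an orthonormal frame. In the Euclidean coordinates, $dh(X)=h(X)$ and $\nabla dh(X,Y)=-h(\Gamma(X,Y))$. Now use \eqref{gauss} and take the supremum over $h$.
\end{proof}

\section{The Bergman kernel along rays}

No curvature assumption is made in this section. Let $\mathbb D(b,s)$ denote the disc with center $b$ and radius $s$. For a complex measure $\nu$ on $\overline{\mathbb D(0,2)}$, the Cauchy transform $\widehat\nu(w)=\int(w-\zeta)^{-1}d\nu(\zeta)$ is holomorphic off the support of $\nu$. By Fubini's theorem,
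\begin{equation}\label{energy}
\int_{\mathbb D(0,2)}|\widehat\nu|^2\,dv\le C\iint\log\frac8{|\zeta-\zeta'|}\,d|\nu|(\zeta)\,d|\nu|(\zeta'),
\end{equation}
where $dv$ is Lebesgue measure and $C$ is an absolute constant.

\begin{lemma}\label{ray1}
Let $G\subset\mathbb D(0,2)$ be an open set containing $0$, and let $R(\theta)$ be the smallest $t>0$ with $te^{i\theta}\notin G$. Then for almost every $\theta$,
$$
\int_0^{R(\theta)}K_G(te^{i\theta})\,dt=\infty .
$$
\end{lemma}

\begin{proof}
The function $R$ is lower semicontinuous and has a positive lower bound. Let $\mu$ be the image of $d\theta$ under $\theta\mapsto R(\theta)e^{i\theta}$. Then $\mu$ is supported in $\p G$, and there is $C_0$ with
\begin{equation}\label{frost}
\mu(\mathbb D(b,s))\le C_0s\qquad\hbox{for all } b\in\CC,\ s>0.
\end{equation}
The dyadic squares of side $2^{-j}$ whose mass is less than $2^{-5j/2}$ have total mass $O(2^{-j/2})$. By the Borel--Cantelli lemma, $\mu$-almost every $b$ therefore satisfies $\mu(\mathbb D(b,s))\ge s^3$ for all small $s$.

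Fix such a point $b=R(\theta)e^{i\theta}$ and a small $s$. Let $m=\mu(\mathbb D(b,s))$, and let $\nu$ be the restriction of $\mu/m$ to $\mathbb D(b,s)$. By \eqref{frost}, for each $\zeta$ in the support of $\nu$,
$$
\int\log\frac8{|\zeta-\zeta'|}\,d\nu(\zeta')=\int_0^8\nu(\mathbb D(\zeta,t))\,\frac{dt}t
\le\int_0^8\min\Big(1,\frac{C_0t}m\Big)\frac{dt}t\le C_1\log\frac1s .
$$
Hence $\widehat\nu\in A^2(G)$ and $\|\widehat\nu\|^2\le C_2\log(1/s)$ by \eqref{energy}. If $|w-b|=2s$ and $|\zeta-b|\le s$, then $\Re\frac{w-b}{w-\zeta}\ge\frac23$, so $|\widehat\nu(w)|\ge1/(3s)$. Taking $w=(R(\theta)-2s)e^{i\theta}\in G$, we get
$$
K_G(w)\ge\frac1{9C_2\,s^2\log(1/s)} .
$$
This function of $s$ is not integrable near $0$.
\end{proof}

\begin{lemma}\label{polar}
Let $G\subset\mathbb D(0,2)$ be open and let $Q$ be a disc. Suppose that $Q\sm G$ has area zero and that $\int_{Q\cap G}K_G\,dv<\infty$. Then $Q\sm G$ is polar.
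\end{lemma}

\begin{proof}
Otherwise a compact subset of $Q\sm G$ carries a probability measure $\mu$ of finite logarithmic energy. Let $W$ be the space of Cauchy transforms of the measures $\varphi\mu$ with $\varphi\in L^\infty(\mu)$. By \eqref{energy}, $W\subset A^2(G)$. The measure $\mu$ has no atoms, and $\varphi\mu$ is recovered from its transform on $Q$ by applying $\bar\p$. Since $Q\sm G$ has area zero, $W$ is infinite dimensional.

Every $f\in W$ is holomorphic off the support of $\mu$ and vanishes at infinity. Apply the mean value inequality on a circle in $Q$ that surrounds this support, and the maximum principle outside that circle. This gives $\sup_{\CC\sm Q}|f|\le C\|f\|_{L^2(Q)}$, and hence
$$
\int_G|f|^2dv\le C'\int_{Q\cap G}|f|^2dv,\qquad f\in W.
$$
For an infinite orthonormal sequence $\{f_j\}$ in $W$, we obtain
$$
\int_{Q\cap G}K_G\,dv\ge\sum_j\int_{Q\cap G}|f_j|^2dv=\infty,
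$$
a contradiction.
\end{proof}

Fix $z\in\O$. For a unit vector $u\in\CC^n$, let $R(u)$ be the smallest $t>0$ with $z+tu\notin\O$. Apply Lemma \ref{ray1} and (I) in each complex line through $z$. By Fubini's theorem,
\begin{equation}\label{ray}
\int_0^{R(u)}K(z+tu)\,t^{2n-1}dt=\infty\qquad\hbox{for almost every } u.
\end{equation}
The factor $t^{2n-1}$ is harmless, since the divergence occurs at $t=R(u)$.

\begin{proof}[Proof of Theorem \ref{E}]
For almost every $u$, \eqref{ray} holds and all the integrals $\int_0^{R(u)}|e_j(z+tu)|^2t^{2n-1}dt$ are finite. Suppose that the segment in such a direction has finite Bergman length. Then $\B(z+tu)$ has a limit in $\PP^\infty$ as $t\to R(u)$. If the $j$-th coordinate of the limit is nonzero, then $K\le C|e_j|^2$ near the end of the segment. This contradicts \eqref{ray}.
\end{proof}

The next proposition is the removability criterion that we need. Its hypothesis involves only the points that are visible from $z$.

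\begin{proposition}\label{remove}
Let $z\in\O$ and let $E=\{z+X:q(X)<1\}$, where $q$ is a positive definite Hermitian form. Let $\Sigma$ be the set of $w\in E$ for which the segment $[z,w]$ lies in $\O$. If $K\le|f|^2$ on $\Sigma$ for some $f\in A^2(\O)$, then $E\subset\O^*$.
\end{proposition}

\begin{proof}
The set $\Sigma$ is open and $\int_\Sigma K\,dv<\infty$. By \eqref{ray}, the directions $u$ with $z+R(u)u\in E$ form a set of measure zero. So $E\sm\Sigma$ has measure zero. By continuity, $K\le|f|^2$ on all of $E\cap\O$.

Fix $j$, and consider the complex lines $\ell$ that are parallel to the $z_j$-axis and meet $E$. Each $E\cap\ell$ is a disc. For almost every such line, $(E\cap\ell)\sm\O$ has area zero and, by (I),
$$
c_n\int_{E\cap\O\cap\ell}K_{\O\cap\ell}\,dv\le\int_{\O\cap\ell}|f|^2dv<\infty .
$$
By Lemma \ref{polar}, $(E\cap\ell)\sm\O$ is then polar, and by (II), $f$ extends holomorphically to $E\cap\ell$. Regarding $f$ as an element of $L^2(E)$, we conclude that $\p f/\p\bar z_j=0$ in $E$ in the sense of distributions.

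This holds for every $j$, so $f$ extends holomorphically to $E$. Therefore $K$ is bounded near each point of $E\sm\O$. These are boundary points of $\O$, and they belong to $\O^*$ by (III).
\end{proof}

\section{Bergman metrics with scalar curvature bounded from below}

In this section $S\ge-a$, and $L$ and $E(z)$ are as in Theorem \ref{C}. Note that $L\ge1$. By Lemma \ref{chr}, all eigenvalues of $g$ are at least $1$. In particular,
\begin{equation}\label{eig}
1\le\Lambda^2\le\det g .
\end{equation}

\begin{lemma}\label{segment}
Let $z\in\O$ and $w\in E(z)$, and suppose that $[z,w]\subset\O$. Then $g\le4g(z)$ on $[z,w]$, and $K(w)\le2|K(w,z)|^2/K(z)$.
\end{lemma}

\begin{proof}
Put $X=w-z$, and let $Y\ne0$ be a constant vector. Along the segment $z+tX$ we have $\frac d{dt}|Y|_g^2=2\Re\langle\Gamma(X,Y),Y\rangle_g$. Since $|\Gamma(X,Y)|_g\le\Lambda|\Gamma(X,Y)|$, Lemma \ref{chr} gives
$$
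\Big|\frac d{dt}\log|Y|_g\Big|\le L\Lambda|X|_g .
$$
As long as $g\le4g(z)$, the right side is at most $4L\Lambda(z)|X|_{g(z)}<\frac12$. Since $\frac12<\log2$, a continuity argument shows that $g\le4g(z)$ for $0\le t\le1$.

The Bergman length of the segment is thus at most $2|X|_{g(z)}<\frac14$. The second assertion follows from \eqref{angle}, as $\cos^2\frac14>\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
For $z\in\O$, Lemma \ref{segment} allows us to apply Proposition \ref{remove} to $E(z)$, with $f=\sqrt{2/K(z)}\,K(\cdot,z)$. Hence $E(z)\subset\O^*$. For $z\in\O^*$, each point of $E(z)$ lies in $E(z')$ for all $z'\in\O$ close to $z$, so the inclusion holds again. Finally, $E(z)$ contains the Euclidean ball with center $z$ and radius $1/(8L\Lambda(z)^2)$. Together with \eqref{eig}, this proves \eqref{blow}.
\end{proof}

\begin{lemma}\label{min}
Suppose that $S$ is bounded from below and that $K\le C(\det g)^{N}$ on $\O^*$ for some $C,N>0$. Then $\inf_\O S\le-n/N$.
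\end{lemma}

\begin{proof}
Let $N'>N$. By \eqref{blow}, the function $N'\log\det g-\log K$ tends to $+\infty$ at $\p\O^*$, so it has a minimum point in $\O^*$. At that point $-N'\Ric-g\ge0$, and hence $S\le-n/N'$. It remains to let $N'\to N$ and to recall that $\O$ is dense in $\O^*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
We may assume that $S$ is bounded from below. The volume of $E(z)$ is a constant multiple of $(\Lambda^{2n}\det g)^{-1}(z)$. By the mean value inequality on $E(z)\subset\O^*$ and by \eqref{eig},
$$
K\le C\Lambda^{2n}\det g\le C(\det g)^{n+1}.
$$
Lemma \ref{min} gives $\inf S\le-n/(n+1)$. The bound for $H$ follows, since $H$ has mean value $2S/(n(n+1))$.
\end{proof}

\section{Completion of the Bergman metric}

We now assume that $\Delta^kS$ is bounded from below for each $k\ge0$. All constants in this section are independent of the point $z\in\O^*$ and of the basis adapted to it. We write $\p^\alpha$ for derivatives in the coordinates $\xi$, and $\Delta_0=\sum\p^2/\p\xi_j\p\bar\xi_j$.

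\begin{lemma}\label{taylor}
For every multi-index $\alpha$ there is $C_\alpha$ such that $\|\p^\alpha\psi(0)\|\le C_\alpha$.
\end{lemma}

\begin{proof}
Let $\psi_m$ be the homogeneous part of $\psi$ of degree $m$. Let $k\ge0$, and assume that the coefficients of $\psi_2,\dots,\psi_{k+1}$ are bounded. This assumption is empty for $k=0$.

The number $\Delta^kS(z)=-\Delta^{k+1}\log\det g\,(0)$ is a universal polynomial in the Taylor coefficients of $g-I$, where $g$ is expressed in the coordinates $\xi$. In each of its monomials, the bidegrees of the factors add up to $(k+1,k+1)$. Its linear part is $-\Delta_0^{k+2}D(0)$. Every term of $g-I$ has degree at least one in $\xi$ and at least one in $\bar\xi$. So the nonlinear monomials contain only coefficients of bidegree at most $(k,k)$. By \eqref{pot}, these are polynomials in the inner products of the coefficients of $\psi_2,\dots,\psi_{k+1}$, and they are bounded.

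For the same reason, the part of $D$ of bidegree $(k+2,k+2)$ differs from $\|\psi_{k+2}\|^2$ by a polynomial with bounded coefficients. Therefore
$$
\sum_{|\alpha|=k+2}\frac{(k+2)!}{\alpha!}\,\|\p^\alpha\psi(0)\|^2=\Delta_0^{k+2}\|\psi_{k+2}\|^2\le-\Delta^kS(z)+C .
$$
The right side is bounded from above, and the lemma follows by induction.
\end{proof}

Lemma \ref{taylor} says nothing about the growth of $C_\alpha$. Theorem \ref{C} supplies this information.

\begin{proposition}\label{radius}
There is $r\in(0,1)$ such that, for every $z\in\O^*$, the Taylor series of $\psi$ converges on the ball $B_r=\{|\xi|<r\}$, and its sum satisfies $\|\psi\|\le1$ there.
\end{proposition}

\begin{proof}
Fix $z$ and an adapted basis. Let $U\subset\O^*$ be the open set where $e_0\ne0$ and $d\xi_1\wedge\dots\wedge d\xi_n\ne0$. On $U$ the functions $\xi_j$ are local coordinates, so $\p^\alpha$ and $\Delta_0$ are defined there. Put
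$$
\rho=|\xi|^2+\|\psi\|^2+\sum_j\Big\|\frac{\p\psi}{\p\xi_j}\Big\|^2,\qquad V_t=\{w\in U:\rho(w)\le t\},\quad 0\le t\le1 .
$$
Then $z\in V_0$, and on $V_1$ we have
\begin{equation}\label{comp}
K\le2|e_0|^2,\qquad \tfrac14|d\xi|^2\le g\le2|d\xi|^2 .
\end{equation}
These inequalities pass to limit points in $\O^*$, and such points therefore lie in $U$. So each $V_t$ is closed in $\O^*$.

Let $J$ be the Jacobian determinant of the Euclidean coordinates with respect to $\xi$. It is holomorphic and nowhere zero on $U$. By \eqref{comp}, $|J|^2\le2^n/\det g$ on $V_1$. Thus $\log|J|$ is bounded from above on $V_1$ and, by \eqref{blow},
\begin{equation}\label{barrier}
\log|J(w)|\to-\infty\qquad\hbox{as } w\in V_1 \hbox{ tends to } \p\O^*.
\end{equation}

We claim that each $\p^\alpha\psi$ is bounded on $V_1$, uniformly in $z$. Let $z'\in V_1$, and let $\gamma'=(1,\xi',\psi')$ come from a basis adapted to $z'$. There is a unitary operator $T$ with $\gamma=T\gamma'/(T\gamma')_0$, and $|(T\gamma')_0|^2\ge\frac12$ at $z'$ by \eqref{comp}. By Lemma \ref{taylor}, the derivatives of $\xi$ and $\psi$ with respect to $\xi'$ are bounded at $z'$, order by order. The matrix $\p\xi/\p\xi'$ has a bounded inverse there, again by \eqref{comp}. The claim follows from the chain rule. In particular, there is $A\ge1$ with
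$$
2|\p\rho|^2+2|\Delta_0\rho|\le A^2\qquad\hbox{on } V_1,
$$
where $\p$ denotes the gradient $(\p/\p\xi_1,\dots,\p/\p\xi_n)$.

Now let $h=\p^\alpha\psi$ and $0\le s<t\le1$. We show that
\begin{equation}\label{bern}
\sup_{V_s}\|\p h\|\le\frac A{t-s}\,\sup_{V_t}\|h\| .
\end{equation}
Put $\chi=t-\rho$, $p=\|\p h\|^2$ and $q=\|\p\p h\|^2$. Since $h$ is holomorphic, $\Delta_0\|h\|^2=p$, $\Delta_0p=q$ and $|\p p|\le\sqrt{pq}$. On $V_t$ we have $0\le\chi\le1$, and so
$$
\Delta_0(\chi^2p)\ge\chi^2q-4\chi|\p\chi|\sqrt{pq}+\big(2|\p\chi|^2-2|\Delta_0\chi|\big)p\ge-A^2p .
$$
Hence, for $\eta>0$, the function
$$
Q_\eta=\chi^2p+A^2\|h\|^2+\eta\big(\log|J|+|\xi|^2\big)
$$
satisfies $\Delta_0Q_\eta>0$ on $V_t$. Its first two terms are bounded by the claim. By \eqref{barrier} it therefore attains its maximum on $V_t$, necessarily at a point where $\chi=0$. Thus $Q_\eta\le A^2\sup_{V_t}\|h\|^2+C\eta$ on $V_t$. Letting $\eta\to0$ at each point gives \eqref{bern}.

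We have $\|\psi\|\le1$ on $V_1$. Applying \eqref{bern} $k$ times with $t-s=1/k$, we get $\|\p^\alpha\psi(0)\|\le(Ak)^k$ for $|\alpha|=k$. Therefore
$$
\|\psi_k(\xi)\|\le\frac{(Ak)^k}{k!}\Big(\sum_j|\xi_j|\Big)^k\le\big(eA\sqrt n\,|\xi|\big)^k ,
$$
and we may take $r=1/(2eA\sqrt n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
For $z\in\O^*$, Proposition \ref{radius} extends $\gamma$ to a holomorphic map $\gamma_z=(1,\xi,\psi(\xi))$ on $B_r$. We return to the original coordinates of $\PP^\infty$ by the unitary change of basis, and obtain a holomorphic embedding $[\gamma_z]:B_r\to\PP^\infty$. The metric that it induces is at least $\frac19|d\xi|^2$.

Each Euclidean coordinate function, multiplied by $e_0$, belongs to $A^2(\O)$. Near $z$ it is therefore a continuous linear functional of $\gamma$. So the inverse of the chart $\xi$ extends to a holomorphic map $F_z:B_r\to\CC^n$. Let $Z_z$ be its critical set, which does not contain $0$. We claim that
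\begin{equation}\label{chart}
F_z(B_r\sm Z_z)\subset\O^*,\qquad \B\circ F_z=[\gamma_z]\quad\hbox{on } B_r\sm Z_z .
\end{equation}
Let $O$ be the set of points of $B_r\sm Z_z$ near which \eqref{chart} holds. It is open and contains $0$. Suppose that points $\xi^\nu\in O$ converge to $\xi\in B_r\sm Z_z$. On $O$, the metric $F_z^*g$ is the one induced by $[\gamma_z]$. Since $dF_z(\xi)$ is invertible, $\Lambda(F_z(\xi^\nu))$ is bounded. By \eqref{blow}, $F_z(\xi)\in\O^*$, and $\xi\in O$ by the identity theorem. As $B_r\sm Z_z$ is connected, \eqref{chart} follows.

Let $\widehat\O$ be the set of germs of the submanifolds $[\gamma_z](B_r)$ at their points, for all $z\in\O^*$. The maps $[\gamma_z]$ give an atlas, and $\widehat\O$ is Hausdorff. Indeed, two germs that cannot be separated have the same base point and tangent space. They are graphs over a common ball and agree on an open subset of it, so they are equal. The base point map $\widehat\O\to\PP^\infty$ is a holomorphic immersion, and we give $\widehat\O$ the induced real analytic K\"ahler metric.

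Since $\B$ is a one-to-one immersion, it identifies $(\O^*,g)$ with an open subset of $\widehat\O$. By \eqref{chart}, this subset contains $B_r\sm Z_z$ in each chart. So it is dense, and $\widehat\O$ is connected. The maps $F_z$ agree with the inclusion on $\O^*$, and thus define a holomorphic map $F:\widehat\O\to\CC^n$. Its critical set is exactly $\widehat\O\sm\O^*$, which is therefore empty or a hypersurface. It follows that $P=\widehat\O\sm\O$ is closed and pluripolar.

For $z\in\O^*$, the metric ball in $\widehat\O$ with center $z$ and radius $r/6$ lies in the compact set $\{|\xi|\le r/2\}$ of the chart at $z$. Since $\O^*$ is dense, every Cauchy sequence eventually lies in one of these balls. Hence $\widehat\O$ is complete.

It remains to estimate $S$. By \eqref{chart}, $F_z$ is one-to-one on $B_r\sm Z_z$. So the function $\phi=(e_0\circ F_z)\det dF_z$ has $L^2$-norm at most one there, and it extends holomorphically to $B_r$ by (II). The metric is the identity matrix at $\xi=0$, which gives $|\phi(0)|^2=K(z)/\det g(z)$. By the mean value inequality, $K\le C\det g$ on $\O^*$. Lemma \ref{min} now yields $\inf S\le-n$.
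\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
The curvature conditions extend to $\widehat\O$ by continuity, so only the last assertion needs an argument. If $H$ is constant, it is negative because $S\le-n$. The universal cover of $\widehat\O$ is then $\BB^n$, with a metric whose potential is $-\mu\log(1-|w|^2)$ for some $\mu>0$. The expansion of $(1-|w|^2)^{-\mu}$ as a sum of squared moduli of monomials gives a one-to-one isometric immersion into $\PP^\infty$. By Calabi's rigidity theorem \cite{Ca}, the composition $\BB^n\to\widehat\O\to\PP^\infty$ is congruent to it. So the covering map is one-to-one, and $\widehat\O=\BB^n$.
\end{proof}

We end with two statements that we have not been able to prove. The bounds on $\Delta^kS$ for $k\ge1$ served only to exclude branching of the completion where the Jacobian $J$ vanishes. This suggests the first.

\begin{conjecture}
The conclusion of Theorem \ref{A} holds as soon as $S$ is bounded from below.
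\end{conjecture}

This would give the sharp bounds $\inf S\le-n$ and $\inf H\le-2/(n+1)$ in Corollary \ref{D}. The case of equality would be a one-sided form of Lu's theorem.

\begin{conjecture}
A bounded pseudoconvex domain in $\CC^n$ whose Bergman metric satisfies $H\ge-2/(n+1)$ is biholomorphic to the ball with a closed pluripolar set removed.
\end{conjecture}

\begin{thebibliography}{HHL}\small

\bibitem[Ca]{Ca} E. Calabi, Isometric imbedding of complex manifolds, Ann. of Math. 58 (1953), 1--23.

\bibitem[Car]{Car} L. Carleson, Selected Problems on Exceptional Sets, Van Nostrand, 1967.

\bibitem[DW]{DW} R. X. Dong and B. Wong, Bergman--Calabi diastasis and K\"ahler metric of constant holomorphic sectional curvature, Pure Appl. Math. Q. 18 (2022).

\bibitem[EG]{EG} P. Ebenfelt and S. Ganguly, Rigidity of extremal and cscK Bergman metrics on pseudoconvex domains, arXiv:2610.04590.

\bibitem[ETX]{ETX} P. Ebenfelt, J. N. Treuer and M. Xiao, A new strong rigidity phenomenon for the Bergman metric, arXiv:2608.15998.

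\bibitem[HHL]{HHL} C.-Y. Hsiao, X. Huang and X. Li, Localization of Bergman kernels and the Cheng--Yau conjecture on real analytic pseudoconvex domains, arXiv:2604.05542.

\bibitem[HL1]{HL1} X. Huang and S.-Y. Li, Bergman metrics with constant holomorphic sectional curvatures, with an appendix by J. N. Treuer, J. Reine Angew. Math. 822 (2025), 203--220; arXiv:2302.13456.

\bibitem[HL2]{HL2} X. Huang and S.-Y. Li, On point separation of Bergman space on Stein manifolds with constant holomorphic sectional curvature, arXiv:2602.06813.

\bibitem[HX]{HX} X. Huang and X. Li, A note on csc Bergman metric, arXiv:2606.01319.

\bibitem[Hu]{Hu} D. Hulin, Sous-vari\'et\'es complexes d'Einstein de l'espace projectif, Bull. Soc. Math. France 124 (1996), 277--298.

\bibitem[Ir]{Ir} M. Irgens, Continuation of $L^2$-holomorphic functions, Math. Z. 247 (2004), 611--617.

\bibitem[Ko]{Ko} S. Kobayashi, Geometry of bounded domains, Trans. Amer. Math. Soc. 92 (1959), 267--290.

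\bibitem[LL]{LL} X. Li and T. Liu, CSC Bergman metrics are Einstein on pseudoconvex domains, arXiv:2609.24853.

\bibitem[Lu]{Lu} Q.-K. Lu, On Kaehler manifolds with constant curvature, Chinese Math.--Acta 8 (1966), 283--298.

\bibitem[NN]{NN} Yu. Nesterov and A. Nemirovskii, Interior-Point Polynomial Algorithms in Convex Programming, SIAM, 1994.

\bibitem[OT]{OT} T. Ohsawa and K. Takegoshi, On the extension of $L^2$ holomorphic functions, Math. Z. 195 (1987), 197--204.

\bibitem[PZ]{PZ} P. Pflug and W. Zwonek, $L^2_h$-domains of holomorphy and the Bergman kernel, Studia Math. 151 (2002), 99--108.

\bibitem[Ya]{Ya} S.-T. Yau, Problem section, in Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton Univ. Press, 1982, 669--706.

\bibitem[Yu]{Yu} Y. Yuan, Pseudoconvex domains in complex Euclidean space with finite-dimensional Bergman spaces, arXiv:2610.21749.

\bibitem[Zw]{Zw} W. Zwonek, Wiener's type criterion for Bergman exhaustiveness, Bull. Polish Acad. Sci. Math. 50 (2002), 297--311.

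\end{thebibliography}
\end{document}
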